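\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}

\begin{document}

\title[Observable sets on negatively curved manifolds]{Observable sets for Schr\"odinger equations on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

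\begin{abstract}
We determine the observable sets for the Schr\"odinger equation on hyperbolic space of any dimension. More generally, consider a simply connected manifold of bounded geometry with sectional curvature at most $-a^2<0$, and any bounded real potential. We prove that a measurable set is observable at some time if and only if it is observable at any time, if and only if it is thick. The proof yields a Logvinenko--Sereda inequality for frequency windows of width comparable to $1/\log\lambda$ around $\lambda$, with a constant independent of $\lambda$, and this width is optimal. Thickness also characterizes observability on convex co-compact hyperbolic surfaces. We adapt an argument of Wan and Zhang for the lattice $\Z$. The new point is that negative curvature makes high-frequency quasimodes locally one-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the control of Schr\"odinger equations is to describe all sets from which the solutions can be observed. We solve it for hyperbolic spaces and for a class of manifolds of variable negative curvature.

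Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold of dimension $d\ge2$. We assume that it has \emph{bounded geometry}: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. We consider
\begin{equation}\label{eq:S}
\begin{cases}
i\partial_tu=Hu, & (x,t)\in M\times\R,\\
u(\cdot,0)=u_0\in L^2(M),
\end{cases}
\end{equation}
where $H=-\Delta+V$ and $V\in L^\infty(M;\R)$. The operator $H$ is self-adjoint on $H^2(M)$, and $C_c^\infty(M)$ is a core. We write $\|f\|$ for the norm in $L^2(M)$ and $\|f\|_G$ for the norm in $L^2(G)$.

\begin{definition}
Let $E\subset M$ and $J\subset\R$ be measurable. We call $E$ \textbf{observable on $J$} if there is $C_{\rm obs}>0$ such that
\begin{equation}\label{eq:obs}
\|u_0\|^2\le C_{\rm obs}\int_J\|e^{-itH}u_0\|_E^2\dd t,
\qquad\forall u_0\in L^2(M).
\end{equation}
If this holds with $J=(0,T)$ for one $T>0$, then $E$ is \textbf{observable at some time}. If it holds for all $T>0$, then $E$ is \textbf{observable at any time}.
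\end{definition}

By duality \cite{TW09}, inequality \eqref{eq:obs} with $J=(0,T)$ says that any state in $L^2(M)$ can be steered to any other in time $T$ by a square integrable source supported in $E$. Our results therefore also identify the sets of exact controllability. The geometric condition which appears in them is the following.

\begin{definition}
A measurable set $E\subset M$ is \textbf{thick} if there are $R\ge1$ and $\gamma>0$ such that
\begin{equation}\label{eq:thick}
\vol\big(E\cap B(x,R)\big)\ge\gamma,\qquad\forall x\in M.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Assume that $M$ is simply connected, with sectional curvature at most $-a^2<0$. Let $V\in L^\infty(M;\R)$ and let $E\subset M$ be measurable. The following four properties are equivalent:
\begin{enumerate}
\item[(i)] $E$ is observable at some time;
\item[(ii)] $E$ is observable at any time;
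\item[(iii)] $E$ is observable on every set $J\subset\R$ of positive measure;
\item[(iv)] $E$ is thick.
\end{enumerate}
\end{theorem}

The theorem covers the hyperbolic spaces $\Hy^d$, the other noncompact symmetric spaces of rank one, and the universal cover of every closed manifold of negative curvature. A thick set may have empty interior, need not be invariant under any isometry, and may miss whole neighbourhoods of complete geodesics.

The model for Theorem~\ref{thm:main} is the real line. There, Huang, Wang and Wang \cite{HWW22} showed that thickness is equivalent to observability at some time for the free equation. Su, Sun and Yuan \cite{SSY25} obtained all times and bounded continuous potentials. On $\R^d$ with $d\ge2$, sufficient conditions based on periodicity or on the dynamics of lines are given in \cite{Ta23,LBM23,GK26}. These works leave open whether thickness suffices, and we do not address that Euclidean question.

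In negative curvature, earlier work concerns mainly compact manifolds and open sets. Anantharaman and Rivi\`ere \cite{AR12} proved observability under a pressure condition on the set of unobserved geodesics. On compact surfaces every nonempty open set is observable, by the work of Dyatlov, Jin and Nonnenmacher \cite{DJ18,Jin18,DJN22}. Those proofs rest on the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD18}. Its higher-dimensional version \cite{Co25} requires porosity along lines, which thickness does not provide.

The closest noncompact results known to us are two-dimensional. Fu, Gong and Wang \cite{FGW26} consider periodic open subsets of covers of a compact hyperbolic surface. They extend the high-frequency estimate of \cite{DJ18} to these covers and deduce observability when the deck group is virtually abelian. Rouveyrol \cite{Ro24} proves a spectral inequality for thick subsets of $\Hy^2$. Its constant grows exponentially with the frequency, which suits the heat equation but does not give \eqref{eq:obs}. To our knowledge, the observable sets of $\Hy^d$ had not been characterized for any $d\ge2$, even when $V=0$.

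The obstacle on $\R^d$ is the lack of a Logvinenko--Sereda inequality for thin annuli whose constant is independent of the radius; see \cite[Remark~2.2(b)]{HWW22}. The width needed there is of order $1/\lambda$ at frequency $\lambda$. In negative curvature we obtain such an inequality for much wider windows.

\begin{theorem}\label{thm:LS}
Let $M$ be as in Theorem~\ref{thm:main} and let $E$ be thick.
\begin{enumerate}
\item[(i)] There are $C,\delta>0$ with the following property. For $\lambda\ge0$, let $\Pi_\lambda$ be the spectral projector of $\sqrt{-\Delta}$ onto $\{\mu:|\mu-\lambda|\le\delta/\log(2+\lambda)\}$. Then
\[
\|\Pi_\lambda f\|\le C\|\Pi_\lambda f\|_E,\qquad\forall f\in L^2(M).
\]
\item[(ii)] For every $s>\frac12$ and every $J$ of positive measure, \eqref{eq:obs} holds with $H$ replaced by $(-\Delta)^s$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:tube}
In $\Hy^d$, the complement of a tube around a geodesic is thick. For such a set, {\rm(i)} fails if $\delta$ is replaced by any function $\delta(\lambda)\to\infty$, and {\rm(ii)} fails for $s=\frac12$; see Proposition~\ref{prop:sharp}.
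\end{example}

Our strategy is taken from Wan and Zhang \cite{WZ25}, who characterize the observable subsets of $\Z$. They reduce observability to a Hautus resolvent estimate and obtain that estimate by summing a uniform local inequality over all windows of a fixed size. The local inequality holds because a solution of the one-dimensional equation, such as $Ae^{in\theta}+Be^{-in\theta}$, cannot vanish on the observed part of a window. Analyticity in time then turns one observation time into all of them.

This argument appears to be confined to dimension one, since in higher dimensions a local solution can contain waves travelling in arbitrarily many directions. We show that in negative curvature two directions carry almost all the mass. In polar coordinates, the Helmholtz equation takes the form $-w''+L(r)w-\lambda^2w=F$, where the angular operator $L(r)$ decreases exponentially in the sense of forms. Its resolvents therefore increase. Using them as multipliers, we find that each dyadic range of angular frequencies carries at most a fraction $O(\|F\|/(\lambda\|w\|))$ of the mass. There are only $O(\log\lambda)$ such ranges between $1$ and $\lambda$. On most balls of fixed radius, a good quasimode is thus close to $Ae^{i\lambda r}+Be^{-i\lambda r}$, and the one-dimensional argument applies. No fractal uncertainty principle is needed for Theorems~\ref{thm:main} and~\ref{thm:LS}.

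The multiplier argument uses only the geometry at infinity, so it extends to manifolds with trapped geodesics.

\begin{definition}\label{def:ends}
We say that $M$ has \textbf{expanding ends} if there is a closed set $\cN\subset M$, with relatively compact complement, which is isometric to
\[
\big([0,\infty)\times Y,\ \mathrm dr^2+g_r\big),\qquad\partial_rg_r\ge2a\,g_r,
\]
for some $a>0$ and some closed, possibly disconnected, manifold $Y$.
\end{definition}

\begin{theorem}\label{thm:ends}
Assume that $M$ has expanding ends and that, for some $\kappa\in(0,\frac12]$ and every $\chi\in C_c^\infty(M)$,
\begin{equation}\label{eq:LD}
\big\|\chi\,\one_{[\tau,\tau+1]}(-\Delta)\big\|_{L^2\to L^2}\le C_\chi\tau^{-\kappa},\qquad\tau\ge1.
\end{equation}
Then properties {\rm(i)--(iv)} of Theorem~\ref{thm:main} are equivalent for every $V\in L^\infty(M;\R)$ and every measurable $E$. This applies to every convex co-compact hyperbolic surface of infinite area.
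\end{theorem}

\begin{remark}
Two steps of the proof use compactness, so we obtain no explicit bound for $C_{\rm obs}$ as $T\to0$.
\end{remark}

Section~\ref{sec:general} reduces the problem to a high-frequency estimate on any manifold of bounded geometry. Section~\ref{sec:CH} establishes that estimate and proves Theorems~\ref{thm:main} and~\ref{thm:LS}. Theorem~\ref{thm:ends} is proved in Section~\ref{sec:ends}. Appendix~\ref{app} contains the bounds for the volume density used in Section~\ref{sec:CH}.

\section{Observable sets on manifolds of bounded geometry}\label{sec:general}

No sign condition on the curvature is imposed in this section. We use two standard consequences of bounded geometry. The volume of a ball of fixed radius is bounded above and below independently of its centre, and $H^1(M)\subset L^p(M)$ for some $p>2$.

\subsection{The resolvent estimate at bounded energies}

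The first lemma is the counterpart of \cite[Lemma~2.1]{WZ25}, with unique continuation in place of the explicit solution of a recurrence.

\begin{lemma}\label{lem:local}
Let $E$ satisfy \eqref{eq:thick} and let $K,\varepsilon>0$. There is $C>0$ such that, for all $x\in M$, $\tau\in[-K,K]$ and $f\in H^2(M)$,
\[
\|f\|_{B(x,R)}^2\le\varepsilon\|f\|_{B(x,4R)}^2
+C\Big(\|(H-\tau)f\|_{B(x,4R)}^2+\|f\|_{E\cap B(x,R)}^2\Big).
\]
\end{lemma}

\begin{proof}
Otherwise there are $x_j,\tau_j,f_j$ such that
\[
\|f_j\|_{B(x_j,R)}=1,\qquad\|f_j\|^2_{B(x_j,4R)}\le\varepsilon^{-1},
\]
and the expression in parentheses tends to $0$. We use the Cheeger--Gromov compactness theorem \cite[Theorem~2.3]{Ha95}: complete pointed manifolds with uniformly bounded geometry have a smoothly convergent subsequence. Let $(M_\infty,g_\infty,x_\infty)$ be such a limit of $(M,g,x_j)$, and put $B=B(x_\infty,3R)$ and $B'=B(x_\infty,2R)$. For large $j$ there are embeddings $\Psi_j:B\to M$ such that $\Psi_j^*g\to g_\infty$ smoothly and
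\[
B(x_j,R)\subset\Psi_j(B'),\qquad\Psi_j(B)\subset B(x_j,4R).
\]

By interior elliptic estimates, $f_j\circ\Psi_j$ is bounded in $H^2_{\rm loc}(B)$. Along a subsequence it converges in $H^1_{\rm loc}(B)$ to some $f\in H^2_{\rm loc}(B)$, and
\[
V\circ\Psi_j-\tau_j\rightharpoonup W,\qquad
\one_{E\cap B(x_j,R)}\circ\Psi_j\rightharpoonup\theta\ge0
\]
in the weak-$*$ topology of $L^\infty(B)$. In the limit,
\[
\Delta_{g_\infty}f=Wf\ \text{ in }B,\qquad
\|f\|_{B'}\ge1,\qquad\int_{B'}\theta\ge\gamma,\qquad\int_{B'}\theta|f|^2=0.
\]
Hence $Z=\{f=0\}$ has positive measure.

We now argue as in \cite{dFG92}. Let $B_t$ be the ball of radius $t$ around a density point of $Z$. The inequalities of H\"older, Sobolev and Caccioppoli give, for small $t$,
\[
\|f\|_{B_t}\le\vol(B_t\setminus Z)^{\frac12-\frac1p}\|f\|_{L^p(B_t)}
\le C\Big(\frac{\vol(B_t\setminus Z)}{\vol B_t}\Big)^{\frac12-\frac1p}\|f\|_{B_{2t}}.
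\]
The factor on the right tends to $0$ with $t$. By iteration, $\|f\|_{B_t}=O(t^n)$ for every $n$. Aronszajn's theorem states that a solution of $|\Delta f|\le C|f|$ on a connected smooth Riemannian manifold which vanishes to infinite order in this sense is zero \cite[Theorem~17.2.6]{Ho85}. This contradicts $\|f\|_{B'}\ge1$.
\end{proof}

We integrate the inequality of Lemma~\ref{lem:local} over $x\in M$, using
\[
\int_M\|f\|_{B(x,\rho)}^2\dd x=\int_M|f(z)|^2\vol B(z,\rho)\dd z .
\]
For small $\varepsilon$ the first term on the right is absorbed. Thus, for thick $E$ and every $K>0$,
\begin{equation}\label{eq:low}
\|f\|\le C_K\big(\|(H-\tau)f\|+\|f\|_E\big),\qquad|\tau|\le K,\quad f\in H^2(M).
\end{equation}

\subsection{From some time to any time}

For bounded generators, observability does not depend on the observation time, by analyticity \cite[Lemma~2.4]{WZ25}. The next lemma replaces boundedness by a resolvent estimate which improves at high energy. Its first step is the argument of Burq and Zworski \cite{BZ04} and Miller \cite{Mi05}. Burq and Zhu \cite{BZh25a,BZh25b} used resolvent bounds and holomorphic extension in time to treat measurable time sets on compact manifolds. Here no compactness of the resolvent is assumed.

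\begin{lemma}\label{lem:time}
Let $\sA$ be a self-adjoint operator, bounded from below, on a Hilbert space $X$. Let $\sC$ be an operator on $X$ with $\|\sC\|\le1$. Suppose that
\begin{equation}\label{eq:Hautus}
\|f\|\le\beta(\tau)\|(\sA-\tau)f\|+m\|\sC f\|,\qquad\tau\in\R,\quad f\in D(\sA),
\end{equation}
where $m>0$, and $\beta\ge0$ is bounded, continuous and tends to $0$ at $+\infty$. Then for every $J\subset\R$ of positive measure there is $c_J>0$ such that
\[
\int_J\|\sC e^{-it\sA}f\|^2\dd t\ge c_J\|f\|^2,\qquad\forall f\in X.
\]
\end{lemma}

\begin{proof}
We may assume that $\sA\ge0$ and that $J$ is bounded. Write $C_0$ for the space of continuous functions on $[0,\infty)$ which vanish at infinity.

\smallskip\noindent\textbf{Step 1: some time.}
For $\chi\in C_c^\infty(\R)$ put $\widehat\chi(\xi)=(2\pi)^{-1/2}\int e^{it\xi}\chi(t)\dd t$. The Fourier transform of $t\mapsto\chi(t)e^{-it\sA}f$ at $\tau$ is $\widehat\chi(\tau-\sA)f\in D(\sA)$. Apply \eqref{eq:Hautus} to this vector and take the $L^2$ norm in $\tau$. Plancherel's identity and the spectral theorem give
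\begin{equation}\label{eq:chi}
\|\chi\|_{L^2}\|f\|\le\|G_\chi(\sA)f\|
+m\Big(\int_\R|\chi(t)|^2\|\sC e^{-it\sA}f\|^2\dd t\Big)^{1/2},
\end{equation}
where
\[
G_\chi(\mu)=\Big(\int_\R\beta(\mu+\xi)^2\xi^2|\widehat\chi(\xi)|^2\dd\xi\Big)^{1/2}.
\]
By dominated convergence $G_\chi\in C_0$. Also $G_\chi\le\|\beta\|_\infty\|\chi'\|_{L^2}$. Dilating a fixed function supported in $(0,1)$, we can make this bound smaller than $\frac12\|\chi\|_{L^2}$. So there is $T_0>0$ such that
\begin{equation}\label{eq:T0}
\|f\|^2\le C\int_0^{T_0}\|\sC e^{-it\sA}f\|^2\dd t,\qquad\forall f\in X.
\end{equation}

\smallskip\noindent\textbf{Step 2: unobserved states escape to high energy.}
Suppose that the lemma fails. Then there are unit vectors $f_j$ such that
\[
\int_Jq_j(t)\dd t\to0,\qquad q_j(z):=\|\sC e^{-iz\sA}f_j\|^2 .
\]
The map $z\mapsto\sC e^{-iz\sA}f_j$ is holomorphic for $\operatorname{Im}z<0$, continuous up to the real axis, and bounded by $1$. Fix $s>0$, let $P_s(t)=s/(\pi(s^2+t^2))$, and set $\omega=\int_JP_s>0$. We apply the Poisson--Jensen inequality to the scalar products of this map with unit vectors. Since $\log q_j\le0$ and the logarithm is concave, we get
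\[
\log q_j(-is)\le\int_JP_s\log q_j\dd t
\le\omega\log\Big(\frac1\omega\int_JP_s\,q_j\dd t\Big)\longrightarrow-\infty .
\]
Thus $\sC e^{-s\sA}f_j\to0$ for each $s>0$. By the Stone--Weierstrass theorem, the functions $\mu\mapsto e^{-s\mu}$ span a dense subspace of $C_0$. Hence $\sC h(\sA)f_j\to0$ for all $h\in C_0$. In particular, $\sC e^{-it\sA}h(\sA)f_j\to0$ for each $t$. Applying \eqref{eq:T0} to $h(\sA)f_j$ and using dominated convergence, we obtain
\begin{equation}\label{eq:escape}
h(\sA)f_j\to0,\qquad\forall h\in C_0.
\end{equation}

\smallskip\noindent\textbf{Step 3: conclusion.}
Let $q$ be a weak-$*$ limit in $L^\infty(\R)$ of a subsequence of $q_j$. By \eqref{eq:chi} and \eqref{eq:escape},
\[
\int_\R|\chi|^2\dd t\le m^2\int_\R|\chi|^2q\dd t,\qquad\forall\chi\in C_c^\infty(\R).
\]
So $q\ge m^{-2}$ almost everywhere, which contradicts $\int_Jq=0$.
\end{proof}

\begin{proposition}\label{prop:criterion}
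Let $E$ be thick. Suppose that there are $m>0$ and a function $\varepsilon(\lambda)\to0$ such that, for all large $\lambda$,
\begin{equation}\label{eq:HF}
\|f\|\le\varepsilon(\lambda)\|(\Delta+\lambda^2)f\|+m\|f\|_E,\qquad\forall f\in C_c^\infty(M).
\end{equation}
Then, for every $V\in L^\infty(M;\R)$, the set $E$ is observable on every $J$ of positive measure.
\end{proposition}

\begin{proof}
By density, \eqref{eq:HF} holds on $H^2(M)$. Once $\varepsilon(\lambda)\|V\|_\infty\le\frac12$, it gives
\[
\|f\|\le2\varepsilon(\lambda)\|(H-\lambda^2)f\|+2m\|f\|_E .
\]
For $\tau\le-\|V\|_\infty-1$ we have $\|f\|\le\|(H-\tau)f\|$. The remaining bounded range of $\tau$ is covered by \eqref{eq:low}. So \eqref{eq:Hautus} holds for $\sA=H$ and $\sC=\one_E$ with suitable $\beta$ and $m$, and Lemma~\ref{lem:time} applies.
\end{proof}

\subsection{Necessity of thickness}

As in the Euclidean case \cite{HWW22}, we test \eqref{eq:obs} on localized data.

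\begin{proposition}\label{prop:nec}
If $E$ is observable at some time, then $E$ is thick.
\end{proposition}

\begin{proof}
Let \eqref{eq:obs} hold with $J=(0,T)$. Fix $x\in M$, and let $u$ solve \eqref{eq:S} with $u_0=(1-\operatorname{dist}(x,\cdot))_+$. Then $\|u_0\|^2\ge c$, and conservation of mass and energy gives $\|u(t)\|_{H^1}\le C$, with constants independent of $x$ and $t$.

For $\rho>0$ let $\eta=\min\{1,(\operatorname{dist}(x,\cdot)-1)_+/\rho\}$. We have $\eta u_0=0$ and
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int_M\eta|u|^2\Big|
\le2\|\nabla\eta\|_\infty\|u\|\,\|\nabla u\|\le\frac C\rho .
\]
So the mass of $u(t)$ outside $B(x,\rho+1)$ is at most $CT/\rho$ for $0\le t\le T$. Inside this ball we use H\"older's inequality and $H^1\subset L^p$. Then \eqref{eq:obs} gives
\[
c\le C\,C_{\rm obs}\Big(\frac{T^2}\rho+T\vol\big(E\cap B(x,\rho+1)\big)^{1-\frac2p}\Big).
\]
Choosing $\rho$ large, independently of $x$, yields \eqref{eq:thick}.
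\end{proof}

\section{Observable sets on simply connected manifolds}\label{sec:CH}

\subsection{Reduction to one-dimensional waves}

Let $\cN$ be as in Definition~\ref{def:ends}, and let $E$ satisfy \eqref{eq:thick}. In this subsection and the next, constants depend only on $d,a,R,\gamma$, on the bounded geometry of $M$, and on an upper bound for
\begin{equation}\label{eq:b0}
\max_{\{r=0\}}\big(|\nabla^2r|+|\nabla^3r|+|\nabla^4r|\big).
\end{equation}

Let $\sigma$ be the Riemannian measure of $(Y,g_0)$. Define a measure $\nu$ and a function $\varphi$ on $\cN$ by
\[
\mathrm d\nu=\mathrm dr\dd\sigma,\qquad\mathrm d\!\vol=e^{2\varphi}\dd\nu .
\]
The following bounds come from the Riccati equation and are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:geometry}
There are constants $b$ and $C$ such that, on $\cN$,
\[
2a\,g_r\le\partial_rg_r\le2b\,g_r,\qquad|\nabla\varphi|+|\nabla^2\varphi|\le C .
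\]
\end{lemma}

Let $\nabla^T$ be the gradient along the level sets of $r$, and let a prime denote $\partial_r$. On the fixed Hilbert space $L^2(Y,\sigma)$, with scalar product $\langle\cdot,\cdot\rangle$, define $L=L(r)\ge0$ by the form
\[
\langle L(r)v,v\rangle=\int_Y|\nabla^Tv|_{g_r}^2\dd\sigma .
\]
This is a smooth family of self-adjoint elliptic operators with common domain $H^2(Y)$. Since $\sigma$ does not depend on $r$ and $\partial_r(g_r^{-1})\le-2a\,g_r^{-1}$, we have
\begin{equation}\label{eq:monotone}
-\langle L'v,v\rangle\ge2a\langle Lv,v\rangle,\qquad v\in H^2(Y).
\end{equation}

The map $f\mapsto w=e^\varphi f$ is unitary from $L^2(\cN,\vol)$ onto $L^2(\cN,\nu)$. We write $\|\cdot\|_\nu$ and $\|\cdot\|_{\nu,G}$ for the norms in $L^2(\cN,\nu)$ and $L^2(G,\nu)$. The operators $-\partial_r^2+L$ and $-\Delta+2\nabla\varphi\cdot\nabla$ coincide, because both are associated with the form $\int|\nabla w|^2\dd\nu$. Hence
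\begin{equation}\label{eq:conj}
F:=-w''+Lw-\lambda^2w=-e^\varphi(\Delta+\lambda^2)f+\big(|\nabla\varphi|^2-\Delta\varphi\big)w .
\end{equation}

The next lemma is the main step. It shows that a quasimode is close to a function whose angular gradient is small, and not merely small compared with $\lambda$. Radial energy identities are classical in this setting; see for instance \cite{CV02}. The logarithm of the angular operator appears in the conjugate operator of Froese and Hislop \cite{FH89}. Weighting the energy by resolvents of $L(r)$ gives an exact identity, even though the operators $L(r)$ need not commute with each other.

\begin{lemma}\label{lem:angular}
Let $\lambda\ge2$, $w\in C_c^\infty((0,\infty)\times Y)$ and $F=-w''+Lw-\lambda^2w$. Put $w_1(r)=(1+L(r))^{-1}w(r)$ and
\[
D=|w-w_1|^2+|\nabla^Tw_1|^2+\lambda^{-2}|\nabla^Tw|^2 .
\]
Then
\[
\int_\cN D\dd\nu\le\frac{2+2\log\lambda}{a\lambda^2}\,\|F\|_\nu\|w'\|_\nu .
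\]
\end{lemma}

\begin{proof}
First,
\[
\frac{\mathrm d}{\mathrm dr}\Big(\langle w',w'\rangle+\langle(\lambda^2-L)w,w\rangle\Big)
=-\langle L'w,w\rangle-2\operatorname{Re}\langle F,w'\rangle .
\]
Integrating in $r$ and using \eqref{eq:monotone}, we get
\begin{equation}\label{eq:morawetz}
\int_\cN|\nabla^Tw|^2\dd\nu=\int_0^\infty\langle Lw,w\rangle\dd r\le\frac1a\|F\|_\nu\|w'\|_\nu .
\end{equation}

For $\mu>0$ let $\Phi=\mu(\mu+L)^{-1}$. Then $0\le\Phi\le1$, and \eqref{eq:monotone} gives
\begin{equation}\label{eq:Phi}
\Phi'=-\mu(\mu+L)^{-1}L'(\mu+L)^{-1}\ge2a\mu L(\mu+L)^{-2}\ge0 .
\end{equation}
The operator $\Phi(\lambda^2-L)=(\lambda^2+\mu)\Phi-\mu$ is self-adjoint, and its derivative is $(\lambda^2+\mu)\Phi'$. Therefore
\begin{multline*}
\frac{\mathrm d}{\mathrm dr}\Big(\langle\Phi w',w'\rangle+\langle\Phi(\lambda^2-L)w,w\rangle\Big)\\
=\langle\Phi'w',w'\rangle+(\lambda^2+\mu)\langle\Phi'w,w\rangle-2\operatorname{Re}\langle\Phi F,w'\rangle .
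\end{multline*}
Integrating in $r$ and using \eqref{eq:Phi}, we obtain, for every $\mu>0$,
\begin{equation}\label{eq:dyadic}
\int_0^\infty\big\langle\mu L(\mu+L)^{-2}w,w\big\rangle\dd r
\le\frac1{a\lambda^2}\|F\|_\nu\|w'\|_\nu .
\end{equation}

For $t\ge0$,
\[
\frac t{1+t}=\int_1^{\lambda^2}\frac{\mu t}{(\mu+t)^2}\frac{\mathrm d\mu}\mu+\frac t{\lambda^2+t},
\qquad\frac t{\lambda^2+t}\le\frac t{\lambda^2}.
\]
We apply this to $L(r)$ for each $r$. By \eqref{eq:dyadic} and \eqref{eq:morawetz},
\[
\int_0^\infty\big\langle L(1+L)^{-1}w,w\big\rangle\dd r
\le\frac{1+2\log\lambda}{a\lambda^2}\|F\|_\nu\|w'\|_\nu .
\]
Since $w-w_1=L(1+L)^{-1}w$ and $(L^2+L)(1+L)^{-2}=L(1+L)^{-1}$, the left side equals $\int_\cN(|w-w_1|^2+|\nabla^Tw_1|^2)\dd\nu$. Adding $\lambda^{-2}$ times \eqref{eq:morawetz} finishes the proof.
\end{proof}

\subsection{The resolvent estimate at high energies}

Put $\rho=Re^{bR}$. For $x=(s,y)\in\cN$ with $s>R$, define the window
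\[
Q_x=I\times U,\qquad I=(s-R,s+R),\qquad U=\{z\in Y:\operatorname{dist}_{g_s}(y,z)<\rho\}.
\]
By Lemma~\ref{lem:geometry}, $e^{-2bR}g_s\le g_r\le e^{2bR}g_s$ for $r\in I$. A curve of length less than $R$ starting at $x$ stays in $I\times Y$, and its projection to $Y$ has $g_s$-length less than $\rho$. Conversely, each point of $Q_x$ can be reached from $x$ by moving first inside $\{s\}\times U$ and then radially. Consequently,
\begin{equation}\label{eq:window}
B(x,R)\subset Q_x\subset B(x,R+\rho),\qquad\sup_{Q_x}|\varphi-\varphi(x)|\le C .
\end{equation}
Together with \eqref{eq:thick}, this gives a constant $\alpha\in(0,1]$ such that
\begin{equation}\label{eq:alpha}
\nu(E\cap Q_x)\ge\alpha\,\nu(Q_x).
\end{equation}

We first check that a sum of two radial waves cannot be small on $E\cap Q_x$. On $\Z$ this is where an arithmetic condition arises \cite{WZ25}. Here \eqref{eq:alpha} is enough.

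\begin{lemma}\label{lem:twowaves}
If $\lambda\ge2$ and $p(r)=Ae^{i\lambda r}+Be^{-i\lambda r}$, then
\[
\|p\|_{\nu,Q_x}^2\le128\,\alpha^{-3}\|p\|_{\nu,E\cap Q_x}^2 .
\]
\end{lemma}

\begin{proof}
Normalize $|A|^2+|B|^2=1$. With $t=2\lambda r+\theta$ for a suitable constant $\theta$,
\[
2\ge|p|^2=1+2|A||B|\cos t\ge1-|\cos t|\ge\tfrac12\sin^2t .
\]
As $r$ runs over $I$, the variable $t$ runs over an interval of length at least $\pi$. The proportion of such an interval on which $|\sin t|\le\eta$ is at most $2\eta$. Take $\eta=\alpha/4$. Since $\nu$ is a product measure, \eqref{eq:alpha} shows that $|p|^2\ge\alpha^2/32$ on a subset of $E\cap Q_x$ of measure at least $\frac\alpha2\nu(Q_x)$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:window}
With the notation of Lemma~\ref{lem:angular}, for every $x\in\cN$ with $r(x)>R$,
\[
\|w\|_{\nu,Q_x}^2\le C\|w\|_{\nu,E\cap Q_x}^2+C\int_{Q_x}\big(D+\lambda^{-2}|F|^2\big)\dd\nu .
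\]
\end{lemma}

\begin{proof}
By the Gauss equation and Lemma~\ref{lem:geometry}, the curvature of $(Y,g_s)$ is bounded uniformly in $s$. On a complete manifold with Ricci curvature bounded below, balls of radius $\rho$ satisfy the volume doubling inequality and the Poincar\'e inequality
\[
\inf_{z\in\mathbb C}\int_U|v-z|^2\le C\int_U|\nabla v|^2 .
\]
The constants depend only on the dimension, the curvature bound and $\rho$. These are the theorems of Bishop--Gromov and Buser; see \cite[Section~5.6.3]{SC02}. Both are elementary when $\dim Y=1$. By \eqref{eq:window}, they remain true with the measure $\sigma$ and with the gradient of any metric $g_r$, $r\in I$.

Let $\psi=(1-\operatorname{dist}_{g_s}(y,\cdot)/\rho)_+$. By doubling, $\int\psi\dd\sigma\ge c\,\sigma(U)$. So the averaging operator
\[
Pv=\frac{\int v\psi\dd\sigma}{\int\psi\dd\sigma}
\]
is uniformly bounded on $L^2(U,\sigma)$, and it fixes constants. Put $h(r)=Pw(r)$, and write
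\[
w-h=(1-P)(w-w_1)+(1-P)w_1 .
\]
We apply the boundedness of $P$ to the first term and the Poincar\'e inequality to the second. This gives
\begin{equation}\label{eq:wh}
\|w-h\|_{\nu,Q_x}^2\le C\int_{Q_x}\big(|w-w_1|^2+|\nabla^Tw_1|^2\big)\dd\nu .
\end{equation}

Next we test $w''+\lambda^2w=Lw-F$ against the Lipschitz function $\psi$, which does not depend on $r$:
\[
(h''+\lambda^2h)\int\psi\dd\sigma=\int_U\big(\nabla^Tw\cdot\nabla^T\psi-F\psi\big)\dd\sigma .
\]
Since $|\nabla^T\psi|_{g_r}\le1$ for $r\in I$, the Cauchy--Schwarz inequality yields
\[
\|h''+\lambda^2h\|_{\nu,Q_x}^2\le C\int_{Q_x}\big(|\nabla^Tw|^2+|F|^2\big)\dd\nu .
\]
Let $p$ solve $p''+\lambda^2p=0$ with the same Cauchy data as $h$ at $r=s$. Then
\[
h(r)-p(r)=\int_s^r\frac{\sin\lambda(r-t)}\lambda\,(h''+\lambda^2h)(t)\dd t,
\]
so $\|h-p\|_{\nu,Q_x}\le2R\lambda^{-1}\|h''+\lambda^2h\|_{\nu,Q_x}$. Combining this with \eqref{eq:wh}, we get
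\[
\|w-p\|_{\nu,Q_x}^2\le C\int_{Q_x}\big(D+\lambda^{-2}|F|^2\big)\dd\nu .
\]
Lemma~\ref{lem:twowaves} and the triangle inequality complete the proof.
\end{proof}

\begin{proposition}\label{prop:high}
There are constants $C$ and $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and all $f\in C_c^\infty(M)$ supported in $\{r>2R\}$,
\begin{equation}\label{eq:high}
\|f\|\le C\,\frac{\log\lambda}\lambda\,\|(\Delta+\lambda^2)f\|+C\|f\|_E .
\end{equation}
\end{proposition}

\begin{proof}
Let $w=e^\varphi f$. We integrate the inequality of Lemma~\ref{lem:window} over $x\in\{r>R\}$ with respect to $\vol$. By \eqref{eq:window}, for each point $z$ the set $\{x:z\in Q_x\}$ is contained in $B(z,R+\rho)$. If $r(z)>2R$, it contains $B(z,R)$. Hence
\[
\|w\|_\nu^2\le C\|w\|_{\nu,E\cap\cN}^2+C\int_\cN D\dd\nu+C\lambda^{-2}\|F\|_\nu^2 .
\]
Pairing $F$ with $w$ and using $L\ge0$ gives $\|w'\|_\nu^2\le\lambda^2\|w\|_\nu^2+\|F\|_\nu\|w\|_\nu$. Thus $\|w'\|_\nu\le\lambda\|w\|_\nu+\lambda^{-1}\|F\|_\nu$, and Lemma~\ref{lem:angular} yields
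\[
\|w\|_\nu^2\le C\|w\|_{\nu,E\cap\cN}^2
+C\frac{\log\lambda}\lambda\|F\|_\nu\|w\|_\nu+C\lambda^{-2}\|F\|_\nu^2 .
\]
By Young's inequality,
\[
\|f\|\le C\|f\|_E+C\frac{\log\lambda}\lambda\|F\|_\nu .
\]
Finally, $\|F\|_\nu\le\|(\Delta+\lambda^2)f\|+C\|f\|$ by \eqref{eq:conj} and Lemma~\ref{lem:geometry}. The contribution of the last term is absorbed for large $\lambda$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:LS}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) follow from the definitions, and (i)$\Rightarrow$(iv) is Proposition~\ref{prop:nec}. Suppose now that $E$ is thick.

For $o\in M$ put $r=\operatorname{dist}(o,\cdot)-1$ and $\cN=\{r\ge0\}$. By the Cartan--Hadamard theorem and Hessian comparison, $\cN$ satisfies Definition~\ref{def:ends} with the given $a$. The quantity \eqref{eq:b0} is bounded independently of $o$. Indeed, in normal coordinates on $B(o,2)$ we have $r=|x|-1$, and bounded geometry gives uniform bounds for the metric, its inverse and their derivatives. So the constants in Proposition~\ref{prop:high} do not depend on $o$.

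Given $f\in C_c^\infty(M)$, choose $o$ at distance greater than $2R+1$ from $\spt f$. Then Proposition~\ref{prop:high} applies. Thus \eqref{eq:high} holds for all $f\in C_c^\infty(M)$, and Proposition~\ref{prop:criterion} gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
We have just shown that \eqref{eq:high} holds on $C_c^\infty(M)$, and hence on $H^2(M)$. Together with \eqref{eq:low} for $V=0$, it gives
\[
\|f\|\le C\,\frac{\log(2+\lambda)}{1+\lambda}\,\|(\Delta+\lambda^2)f\|+C\|f\|_E,\qquad\lambda\ge0 .
\]
If $\delta\le1$ and $f=\Pi_\lambda f$, then
\[
\|(\Delta+\lambda^2)f\|\le\frac{2\delta(1+\lambda)}{\log(2+\lambda)}\|f\| .
\]
For small $\delta$ this term is absorbed, which proves (i).

For (ii), let $\sA=(-\Delta)^s$. If $\mu,\lambda\ge0$ and $|\mu-\lambda|>\delta/\log(2+\lambda)$, then
\[
|\mu^{2s}-\lambda^{2s}|\ge\max\{\mu,\lambda\}^{2s-1}|\mu-\lambda|
\ge c\,\frac{(1+\lambda)^{2s-1}}{\log(2+\lambda)} .
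\]
By (i) and the spectral theorem, for $f\in D(\sA)$,
\[
\|f\|\le C\|f\|_E+(1+C)\|(1-\Pi_\lambda)f\|
\le C\|f\|_E+C'\frac{\log(2+\lambda)}{(1+\lambda)^{2s-1}}\|(\sA-\lambda^{2s})f\| .
\]
This is \eqref{eq:Hautus} for $\tau\ge0$. For $\tau<0$ we use $\|\sA f\|\le\|(\sA-\tau)f\|$ and the case $\tau=0$. Lemma~\ref{lem:time} now gives (ii).
\end{proof}

\subsection{Optimality of the width}

We write $\Hy^d=\R_r\times\R_y^{d-1}$ with the metric $\mathrm dr^2+e^{2r}|\mathrm dy|^2$. The distance from $(r,y)$ to the geodesic $\{y=0\}$ is $\operatorname{arsinh}(e^r|y|)$. As in \cite[Lemma~2.3]{WZ25}, we truncate a wave to obtain quasimodes which vanish on $E$. The logarithm is the Ehrenfest time, familiar from lower bounds for resolvents \cite{BBR10}.

\begin{proposition}\label{prop:sharp}
The set $E=\{e^r|y|\ge1\}\subset\Hy^d$ is thick. For large $\lambda$ there are unit vectors $f_\lambda$ with
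\[
f_\lambda|_E=0,\qquad\|(\sqrt{-\Delta}-\lambda)f_\lambda\|\le\frac C{\log\lambda}.
\]
Consequently, the assertions of Example~\ref{ex:tube} hold for $E$.
\end{proposition}

\begin{proof}
Every ball of radius $3$ contains a unit ball at distance at least $1>\operatorname{arsinh}1$ from the geodesic. So $E$ is thick.

The unitary map $f\mapsto w=e^{(d-1)r/2}f$ onto $L^2(\mathrm dr\dd y)$ transforms $-\Delta$ into
\[
-\partial_r^2-e^{-2r}\Delta_y+\tfrac14(d-1)^2 .
\]
Fix nonzero $\chi\in C_c^\infty((-1,0))$ and $\psi\in C_c^\infty(\{|y|<1\})$. Let $\ell=\frac14\log\lambda$, and let $f_\lambda$ be the normalization of the function corresponding to $w=e^{i\lambda r}\chi(r/\ell)\psi(y)$. Then $f_\lambda$ vanishes on $E$, and
\[
\lambda\|(\sqrt{-\Delta}-\lambda)f_\lambda\|\le\|(\Delta+\lambda^2)f_\lambda\|
\le C\Big(\frac\lambda\ell+e^{2\ell}\Big)\le\frac{C'\lambda}{\log\lambda}.
\]

If $\Pi_\lambda$ is defined with $\delta(\lambda)\to\infty$, then $\|(1-\Pi_\lambda)f_\lambda\|\le C/\delta(\lambda)\to0$. Thus $\|\Pi_\lambda f_\lambda\|\to1$, whereas $\|\Pi_\lambda f_\lambda\|_E\to0$. Moreover,
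\[
\|e^{-it\sqrt{-\Delta}}f_\lambda\|_E
\le\|(e^{-it\sqrt{-\Delta}}-e^{-it\lambda})f_\lambda\|\le\frac{C|t|}{\log\lambda},
\]
so the group $e^{-it\sqrt{-\Delta}}$ is not observable from $E$ on any bounded interval.
\end{proof}

\section{Observable sets on manifolds with expanding ends}\label{sec:ends}

The compact part of $M$ can no longer be moved away from the support of $f$. Hypothesis \eqref{eq:LD} shows instead that it carries little of the mass of a quasimode.

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
By Propositions~\ref{prop:criterion} and~\ref{prop:nec}, it suffices to prove \eqref{eq:HF} for thick $E$. Let $f\in C_c^\infty(M)$ and $G=(\Delta+\lambda^2)f$. Choose a smooth function $\eta:M\to[0,1]$ which is supported in $\{r>2R\}$ and equals $1$ on $\{r\ge2R+1\}$. Choose $\chi\in C_c^\infty(M;[0,1])$ equal to $1$ near $\spt(1-\eta)$.

Let $\Pi$ be the spectral projector of $-\Delta$ onto $[\lambda^2-\lambda^\kappa,\lambda^2+\lambda^\kappa]$. Splitting this interval into $O(\lambda^\kappa)$ pieces of length at most $1$ and using \eqref{eq:LD}, we get $\|\chi\Pi\|\le C\lambda^{-\kappa}$ for large $\lambda$. Also $\|(1-\Pi)f\|\le\lambda^{-\kappa}\|G\|$. Therefore
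\begin{equation}\label{eq:core}
\|\chi f\|\le C\lambda^{-\kappa}\big(\|f\|+\|G\|\big).
\end{equation}
The commutator $[\Delta,\eta]$ is of first order, and $\chi=1$ near the support of its coefficients. Caccioppoli's inequality gives
\[
\|[\Delta,\eta]f\|\le C\lambda\|\chi f\|+C\lambda^{-1}\|G\| .
\]
Applying Proposition~\ref{prop:high} to $\eta f$, and then \eqref{eq:core}, we obtain
\begin{align*}
\|f\|\le\|\chi f\|+\|\eta f\|
&\le C\log\lambda\,\|\chi f\|+C\frac{\log\lambda}\lambda\|G\|+C\|f\|_E\\
&\le C\lambda^{-\kappa}\log\lambda\,\big(\|f\|+\|G\|\big)+C\|f\|_E .
\end{align*}
For large $\lambda$ this gives \eqref{eq:HF}, with $\varepsilon(\lambda)=2C\lambda^{-\kappa}\log\lambda$.

Finally, let $M$ be a convex co-compact hyperbolic surface of infinite area. It has bounded geometry. Its ends are finitely many funnels with metric $\mathrm dr^2+\cosh^2r\,\mathrm d\theta^2$, and their parts $\{r\ge1\}$ are expanding with $a=\tanh1$. Let $\mathcal R(\lambda)$ be the meromorphic continuation of $(-\Delta-\frac14-\lambda^2)^{-1}$ from $\operatorname{Im}\lambda>0$. Bourgain and Dyatlov \cite[Theorem~2]{BD18} proved that, for every $\epsilon>0$ and $\chi\in C_c^\infty(M)$,
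\[
\|\chi\mathcal R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1+\epsilon}
\]
when $0\le\operatorname{Im}\lambda\le1$ and $|\operatorname{Re}\lambda|$ is large. Take $\epsilon=\frac12$ and $\chi$ real. By Stone's formula, for large $\tau$,
\[
\|\chi\one_{[\tau,\tau+1]}(-\Delta)\|^2=\|\chi\one_{[\tau,\tau+1]}(-\Delta)\chi\|\le C\tau^{-1/4}.
\]
So \eqref{eq:LD} holds with $\kappa=\frac18$.
\end{proof}

\appendix
\section{Bounds for the volume density}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
Put $N=\nabla r$ and $S=\nabla^2r$, and regard $S$ also as a symmetric endomorphism. Then $SN=0$, and $S=\frac12\partial_rg_r\ge a$ on $N^\perp$. The Riccati equation $\nabla_NS+S^2=-\mathrm{Rm}(\cdot,N)N$ gives
\[
\tfrac12\partial_r|S|^2\le-a|S|^2+C|S| .
\]
Hence $S$ and $\nabla_NS$ are bounded. This proves the first assertion.

For a covariant $k$-tensor $T$ let
\[
(S\cdot T)(X_1,\dots,X_k)=\sum_{i=1}^kT(X_1,\dots,SX_i,\dots,X_k).
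\]
In an orthonormal basis of eigenvectors of $S$ one sees that
\[
\langle S\cdot T,T\rangle\ge a\big(|T|^2-|T(N,\cdot,\dots,\cdot)|^2\big).
\]
If $T=\nabla^kh$ for a real function $h$, then $T(N,\cdot,\dots,\cdot)=\nabla_N\nabla^{k-1}h$. Suppose that
\begin{equation}\label{eq:damped}
|\nabla_N\nabla^{k-1}h|\le C,\qquad|\nabla_N\nabla^kh+S\cdot\nabla^kh|\le C .
\end{equation}
Then $\frac12\partial_r|T|^2\le-a|T|^2+aC^2+C|T|$. It follows that $\nabla^kh$, and then $\nabla_N\nabla^kh$, are bounded in terms of $a$, $b$, $C$ and $\max_{\{r=0\}}|\nabla^kh|$. We apply this observation four times.

\smallskip\noindent\textbf{The function $h=r$, with $k=3,4$.}
Differentiate $|\nabla r|^2=1$ covariantly $k$ times and commute derivatives. The terms in which one factor is differentiated $k$ or $k-1$ times produce $2(\nabla_N\nabla^kr+S\cdot\nabla^kr)$. All remaining terms are contractions of tensors $\nabla^jr$ with $1\le j\le k-1$ and $\nabla^i\mathrm{Rm}$ with $i\le k-2$. So \eqref{eq:damped} holds first for $k=3$ and then for $k=4$. The initial values are controlled by \eqref{eq:b0}. Hence $\nabla^3r$ and $\nabla^4r$ are bounded.

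\smallskip\noindent\textbf{The function $h=\varphi$, with $k=1,2$.}
By the first variation of the volume form, $N\varphi=\frac12\Delta r$, which is bounded. Differentiating this identity gives
\begin{gather*}
\nabla_N\nabla\varphi+S\cdot\nabla\varphi=\tfrac12\nabla\Delta r,\\
|\nabla_N\nabla^2\varphi+S\cdot\nabla^2\varphi|
\le C|\nabla^4r|+C\big(|\nabla^3r|+|\mathrm{Rm}|\big)|\nabla\varphi| .
\end{gather*}
On $\{r=0\}$ we have $\varphi=0$. There, $\nabla\varphi=\frac12(\Delta r)N$, the tangential part of $\nabla^2\varphi$ equals $\frac12(\Delta r)S$, and its other components are given by the first of the two relations above. These initial values are controlled by \eqref{eq:b0}. So \eqref{eq:damped} applies with $k=1$ and then with $k=2$, and both $\nabla\varphi$ and $\nabla^2\varphi$ are bounded.
\end{proof}

\end{document}
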